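\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\DeclareMathOperator*{\ave}{ave}
\DeclareMathOperator{\osc}{osc}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\one{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\numberwithin{equation}{section}

\begin{document}

\title{A separable Banach space that has\\ a $C^\infty$-smooth bump and no Lipschitz\\ $C^2$-smooth bump}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the question whether a Banach space with a $C^k$-smooth bump function also has a Lipschitz one. We answer it in the negative for every $2\le k\le\infty$ by constructing a separable Banach space $X$ such that:

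(a) there is a $C^\infty$-smooth bump function on $X$, and

(b) no Lipschitz bump function on $X$ has a locally H\"older derivative.

It follows that all continuous functions on $X$ are uniform limits of $C^\infty$-smooth functions, while both approximation of Lipschitz functions by Lipschitz $C^2$-smooth functions and $C^1$-fine approximation by $C^2$-smooth functions fail on $X$.
\end{abstract}

\bigskip\noindent
\textbf{2020 Math Subject Classification: 46B20, 46G05, 46T20}

\section{Introduction}
Smooth approximation on a Banach space is governed by the bump functions which the space admits, see e.g. \cite[Chapter VIII]{DGZ}, \cite[Chapter 7]{HJ}. Bonic and Frampton \cite{BF} proved that on a separable space with a $C^k$-smooth bump every continuous function is a uniform limit of $C^k$-smooth functions. The results which also control the first derivative assume more, namely a \emph{Lipschitz} $C^k$-smooth bump. For separable spaces with such a bump H\'ajek and Johanis \cite{HJ1} showed that every real Lipschitz function is a uniform limit of Lipschitz $C^k$-smooth functions, and that every real $C^1$-smooth function can be approximated, together with its derivative, by $C^k$-smooth functions. For earlier results of this kind see \cite{Fry,AFGJL}.

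To our knowledge, it has been an open question whether these two assumptions are actually different. Here we show that they are.

\begin{theorem}\label{thm:main}
There is a separable Banach space $X$ with the following properties:
\begin{itemize}
\item[$\mathrm{(a)}$] $X$ admits a $C^\infty$-smooth bump function;
\item[$\mathrm{(b)}$] $X$ admits no Lipschitz bump function with locally H\"older derivative. In particular, it admits no Lipschitz $C^2$-smooth bump function.
\end{itemize}
\end{theorem}

The H\"older condition in (b) cannot be replaced by continuity. A separable space with a $C^1$-smooth bump has an equivalent $C^1$-smooth norm, see \cite[Chapter II]{DGZ}, and hence a Lipschitz $C^1$-smooth bump.

Theorem~\ref{thm:main} shows that the Lipschitz assumption cannot be removed from either of the two results of \cite{HJ1} quoted above.

\begin{corollary}\label{cor:main}
Every continuous function on $X$ is a uniform limit of $C^\infty$-smooth functions. However, there is a Lipschitz $C^1$-smooth function $f$ on $X$ such that every $C^2$-smooth $g$ with $\sup|f-g|<\infty$ has unbounded derivative. Moreover, $X$ has no equivalent $C^2$-smooth norm.
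\end{corollary}

The two usual sources of Lipschitz bumps restrict what an example can look like. One is a $C^k$-smooth norm. The other is the method of Fabian, Whitfield and Zizler \cite{FWZ}, see also \cite[Section V.3]{DGZ}, which turns a smooth bump into one with bounded derivative if the space does not contain $c_0$. On $c_0$ itself there are Lipschitz $C^\infty$-smooth bumps, although by a theorem of Wells \cite{Wells} none of them has bounded second derivative. Note also that every smooth function is locally Lipschitz, so the obstruction in (b) has to be a global one.

We outline the construction. The space $X$ is a completion of a space of finitely supported functions $z=(s,v)$ from a weighted countable set $(I,\mu)$ to $\R^4\times\R^4$. Its bump is built from the function
\begin{equation}\label{eq:sigma}
\sigma(z)=\sum_{i\in I}\mu(i)\sum_{r=1}^4 a(s_r(i))\,v_r(i),
\end{equation}
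where $a$ is odd, vanishes exactly on $[-1,1]$ and grows fast. On the vectors with values in the plane $D=\{u(p,q):\ p,q\in\R\}$, where
\begin{equation}\label{eq:plane}
u(p,q):=\big((2p+q,\,2p-q,\,2q+p,\,2q-p),\ (q,\,-q,\,p,\,-p)\big),
\end{equation}
$\sigma$ dominates an Orlicz modular. On the other hand, if $1/2<p<1$, then $\sigma$ vanishes on the vectors whose only non-zero value is $u(p,0)$, but its derivative in the direction of $v_1$ grows with the weight of the support, because $a(2p)\ne0$.

The norm of $X$ is chosen so that every function with locally H\"older derivative behaves, asymptotically and on average, like an expression of the form \eqref{eq:sigma}. Here we compare averages over consecutive finite blocks, as in the trace argument of Enflo \cite{Enflo}, see also \cite{Davie}. The coefficients which take the place of $a$ vanish on some interval around zero. If the function is Lipschitz, the growth of the derivative just described forces them to vanish on an interval twice as long, and eventually everywhere. To get from local to global statements we use an induction of the type originating in \cite{BF}. It converges because vectors with suitably restricted values form a boundedly complete set even when the Orlicz function fails the $\Delta_2$-condition. This device was used by Leung \cite{Leung} and by Ivanov, Troyanski and Zlateva \cite{ITZ}.

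We do not know whether a space as in Theorem~\ref{thm:main} can have an unconditional basis.

Section~\ref{sec:prelim} contains the known results we use and two auxiliary lemmas. The space is defined in Section~\ref{sec:space} and its bump in Section~\ref{sec:bump}. In Section~\ref{sec:nc} we find a condition which all smooth Lipschitz functions on $X$ satisfy, and derive Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}
All spaces are real and all derivatives are Fr\'echet derivatives. A \emph{bump} is a real function with non-empty bounded support. We write $B(x,R)$ for the open ball and $\ave$ for the arithmetic mean over a finite set.

We need three classical results.
\begin{itemize}
\item Every bounded linear surjection between Banach spaces has a continuous right inverse which maps $0$ to $0$ (Bartle and Graves, see \cite[Section VIII.3]{DGZ}).
\item Every quotient of $c_0$ is isomorphic to a subspace of $c_0$ \cite{JZ}. A $c_0$-sum of a sequence of finite-dimensional spaces embeds in $c_0$, and a quotient of a subspace is a subspace of a quotient. Hence all quotients of such sums embed in $c_0$.
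\item The space $c_0$ has an equivalent $C^\infty$-smooth norm, and on a separable space with a $C^\infty$-smooth bump every continuous function is a uniform limit of $C^\infty$-smooth functions \cite{BF}.
\end{itemize}

Let $f$ be a differentiable function on a Banach space. We call an open ball \emph{regular} for $f$ if $f'$ is H\"older, with some exponent $\alpha\in(0,1]$, on a strictly larger concentric ball. We say that $f'$ is \emph{locally H\"older} if every point is the centre of a regular ball. A ball contained in a regular ball is regular, and a regular ball remains regular when it is slightly enlarged.

If $G'$ is $\alpha$-H\"older with constant $C$ on a ball $B$ which contains the closure of $B(z,\tau)$, then Taylor's formula gives
\begin{equation}\label{eq:interp}
\|G'(z)\|\le 2\tau^{-1}\sup_B|G|+C\tau^\alpha .
\end{equation}

H\'ajek \cite{Hajek} discovered that a function with uniformly continuous derivative on a ball of $c_0$ hardly changes along most unit vectors. We need an averaged quantitative form of this, and include a proof.

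\begin{lemma}\label{lem:cube}
Let $B$ be a regular ball for $f$. There are $\delta,\beta,C>0$ with the following property. If $k\ge1$, $N\ge4^k$ and the vectors $\lambda_1,\dots,\lambda_N$ satisfy $\|\sum c_j\lambda_j\|\le\delta\max|c_j|$ for all scalars $c_j$, then the function
$$
G(z):=\ave_{j\le N}f(z+\lambda_j)-f(z)
$$
satisfies $|G(z)|+\|G'(z)\|\le Ck^{-\beta}$ for all $z\in B$.
\end{lemma}
\begin{proof}
Let $B=B(x,R)$ and let $f'$ be $\alpha$-H\"older, hence bounded, on $B(x,R+2\delta)$. Fix $z\in B(x,R+\delta)$ and set $h(c)=f(z+\sum c_j\lambda_j)-f(z)$ for $c\in[-1,1]^N$.

Let $W=k^{-1}(\epsilon^1+\dots+\epsilon^k)$, where the $\epsilon^l$ are independent and uniformly distributed in $\{-1,1\}^N$. This is the end of a walk in $[-1,1]^N$ with $k$ steps of mean zero. By Taylor's formula each step changes the expectation of $h$ by at most $Ck^{-1-\alpha}$, so $|\E h(W)|\le Ck^{-\alpha}$. The same argument, for the walk which starts at the $j$-th unit vector $e_j$ and moves only the other coordinates, gives
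$$
|\E(h(W)\mid W_j=1)-h(e_j)|\le Ck^{-\alpha}.
$$
The variable $\zeta=2^kN^{-1}\#\{j:\ W_j=1\}$ has mean $1$ and variance at most $2^k/N\le2^{-k}$. Therefore
$$
\Big|\ave_{j\le N}\E(h(W)\mid W_j=1)-\E h(W)\Big|=|\E\big(h(W)(\zeta-1)\big)|\le C2^{-k/2}.
$$
Thus $|G|\le Ck^{-\alpha}$ on $B(x,R+\delta)$. On this ball $G'$ is $\alpha$-H\"older with at most twice the constant of $f'$. Now \eqref{eq:interp} with $\tau=\delta k^{-\alpha/2}$ gives the statement with $\beta=\alpha^2/2$.
\end{proof}

Next we construct the index set. Let
$$
k_n:=\lceil100\cdot1.1^n\rceil,\qquad N_n:=4^{k_n}.
$$
For $k=k_n$ and $N=N_n$ the bound in Lemma~\ref{lem:cube} is $O(n^{-3})$, whatever $\beta$ is.

\begin{lemma}\label{lem:lines}
For $n\ge8$ and $r\in\{1,2,3,4\}$ there are pairwise disjoint finite sets $I_n$, integers $t_n'\ge t_n\ge4n^4N_{n+1}$, and pairwise disjoint non-empty families $\mathcal L_{n,r}$ of subsets of $I_n\cup I_{n+1}$ such that:
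\begin{itemize}
\item[$\mathrm{(i)}$] each $\ell\in\mathcal L_{n,r}$ has $t_n$ points in $I_n$ and $t_n'$ points in $I_{n+1}$;
\item[$\mathrm{(ii)}$] each point of $I_n\cup I_{n+1}$ belongs to exactly $N_n$ members of $\mathcal L_{n,r}$;
\item[$\mathrm{(iii)}$] two distinct members of $\bigcup_{n,r}\mathcal L_{n,r}$ have at most one common point.
\end{itemize}
\end{lemma}
\begin{proof}
Let $G_n$ be a set with $2^{16k_n}$ elements and let $I_n=\{n\}\times G_{n-1}\times G_n$. For $g\in G_n$ let $\Sigma_{n,g}$ consist of the points of $I_n$ with last coordinate $g$ and the points of $I_{n+1}$ with middle coordinate $g$. For fixed $n$ these sets partition $I_n\cup I_{n+1}$. Any two distinct sets $\Sigma_{n,g}$ and $\Sigma_{n',g'}$ have at most one common point.

Let $\mathbb F$ be the field with $2^{12k_{n-1}}$ elements and set
$$
t_n=2^{4k_{n-1}},\qquad t_n'=2^{16k_{n+1}-12k_{n-1}}.
$$
From $10n\le k_{n-1}\le k_{n+1}\le\frac54k_{n-1}$ we get $t_n'\ge t_n\ge4n^4N_{n+1}$, as well as $t_n+t_n'\le|\mathbb F|$ and $4N_n\le|\mathbb F|$. Take disjoint $\Theta,\Theta'\subset\mathbb F$ with $t_n$ and $t_n'$ elements. Identify $\Sigma_{n,g}\cap I_n$ with $\Theta\times\mathbb F$ and $\Sigma_{n,g}\cap I_{n+1}$ with $\Theta'\times\mathbb F$. Choose four disjoint sets of $N_n$ slopes in $\mathbb F$. Let $\mathcal L_{n,r}$ consist of the graphs over $\Theta\cup\Theta'$ of all affine functions with slope in the $r$-th set, taken in each $\Sigma_{n,g}$. Then (i)--(iii) hold.
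\end{proof}

A member $\ell$ of $\mathcal L_{n,r}$ is called a \emph{line} of \emph{level} $n$ and \emph{colour} $r$. We write $\ell^-=\ell\cap I_n$ and $\ell^+=\ell\cap I_{n+1}$.

\section{Definition of the Space}\label{sec:space}
Let $\Psi(t)=\exp(e^t)$. Fix a non-decreasing $C^\infty$-smooth function $\chi$ with $\chi(t)=0$ exactly for $t\le1$, and $\chi(t)=1$ for $t\ge2$. Set
$$
a(t):=\int_0^t\chi(|\tau|)\Psi(|\tau|)\,d\tau,\qquad M(t):=ta(t).
$$
The function $a$ is odd and $C^\infty$-smooth, and $a'$ is even and non-decreasing on $[0,\infty)$. The function $M$ is even and convex. Both vanish on $[-1,1]$, and
\begin{equation}\label{eq:growth}
|a^{(k)}(t)|\le C_k\Psi(2|t|)\quad(k\ge0,\ t\in\R),\qquad M(t)\ge t\Psi(t/2)\quad(t\ge4).
\end{equation}

For $m\ge3$ let $J_m=\{n\in\mathbb N:\ 2^m\le n<2^{m+1}\}$, and for $n\in J_m$ let
$$
\mu_n:=2^{-m},\qquad\eta_n:=2^{m^{2/3}}\mu_n.
$$
Then $1/n\le\mu_n\le2/n$, $\mu_n\le\eta_n\le1$, $\sum_{n\in J_m}\mu_n=1$, and
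\begin{equation}\label{eq:eta}
\eta_n^{1+\alpha}=o(\mu_n)\quad\text{for every }\alpha>0.
\end{equation}
Let $I=\bigcup_{n\ge8}I_n$, let $\mu(i)=\mu_n$ for $i\in I_n$, and let $\mu(S)=\sum_{i\in S}\mu(i)$. A \emph{transversal} is a finite subset of $I$ with at most one point in each $I_n$.

We equip $\R^8=\R^4\times\R^4$ with the maximum norm $|\cdot|$ and identify $\xi\in\R^4$ with $(\xi,0)$. By $f_1,\dots,f_4$ we denote the unit vectors of the second factor. Let $X_0$ be the space of finitely supported functions $z:I\to\R^8$. We write $z=(s,v)$, or $(s^z,v^z)$ if necessary. The function equal to $u\in\R^8$ on $S$ and to $0$ elsewhere is $u\one_S$, and $ue_i:=u\one_{\{i\}}$. Set
$$
\|z\|_{n,1}=\sum_{i\in I_n}|z(i)|,\qquad\|z\|_{n,\infty}=\max_{i\in I_n}|z(i)|,\qquad\|z\|_0=\sup_n\eta_n\|z\|_{n,1},
$$
$$
\|z\|_M=\inf\Big\{\lambda>0:\ \sum_{i\in I}\mu(i)M(|z(i)|/\lambda)\le1\Big\}.
$$
Since $M(1)=0$, we have $\|z\|_M\le\max_i|z(i)|$. For $\ell\in\mathcal L_{n,r}$ let
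$$
\osc_\ell(z):=\ave_{i\in\ell^-,\ j\in\ell^+}|s_r(i)-s_r(j)|,\qquad
b_\ell:=\frac1{\mu_n}\ave_{i\in\ell^-}f_re_i-\frac1{\mu_{n+1}}\ave_{i\in\ell^+}f_re_i.
$$

\begin{definition}
A vector $z=(s,0)\in X_0$ is \emph{$n$-admissible} if it is supported in $I_n\cup I_{n+1}$, $\max_i|z(i)|\le1$, and $\osc_\ell(z)\le j^{-3}$ for every $j$ and every line $\ell$ of level $j$.
\end{definition}

\begin{fact}\label{fact:adm}
Let $z=(s,0)$ be supported in $I_n\cup I_{n+1}$ and let $\max_i|z(i)|\le1$. Assume that, for each $r$, on every line of colour $r$ the function $s_r$ is constant outside a set of at most $N_n$ points. Then $z$ is $n$-admissible.
\end{fact}
Indeed, only lines of level $j\ge n-1$ meet the support of $z$, and for them $\osc_\ell(z)\le2N_n/t_j\le j^{-3}$.

Let $K_m$ be the absolutely convex hull of the following vectors:
\begin{itemize}
\item[(K1)] $\sum_{n\in J_m}u_ne_{i_n}$, where $u_n\in\R^8$, $|u_n|\le1$ and $i_n\in I_n$;
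\item[(K2)] $\eta_n^{-1}f_re_i$, where $n\in J_m$, $i\in I_n$ and $1\le r\le4$;
\item[(K3)] $(\log m)z$, where $z$ is $n$-admissible for some $n\in J_m$;
\item[(K4)] $4^mb_\ell$, where $\ell$ is a line with level in $J_m$.
\end{itemize}
The set $K_m$ is compact and its members are supported in the union of the sets $I_n$ with $2^m\le n\le2^{m+1}$. Let $P_m$ be the span of $K_m$ with unit ball $K_m$, and let $P$ be the $c_0$-sum of the spaces $P_m$. For a finitely supported $d=(d_m)\in P$ set $Td=\sum_md_m\in X_0$. Let $Y\subset X_0$ consist of the functions with values in the plane $D$, see \eqref{eq:plane}. Define
\begin{equation}\label{eq:norm}
\|z\|:=\inf\big\{\max(\|y\|_M,\|y\|_0)+\|d\|_P:\ z=y+Td\big\},
\end{equation}
where $y\in Y$ and $d\in P$ is finitely supported. Because of (K1) this is finite on $X_0$. The coordinate functionals are bounded, since they are bounded for $\|\cdot\|_0$ and each of them vanishes on all but at most two of the spaces $P_m$. So \eqref{eq:norm} is a norm.

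We let $X$ be the completion of $X_0$. It is separable, and $T$ extends to a contraction from $P$ to $X$. Let $S$ be a transversal, $u\in\R^8$, $n\in J_m$ and $i\in I_n$. Let $z$ be $n$-admissible and let $\ell$ have level $n$. Then (K1)--(K4) give
\begin{equation}\label{eq:small}
\|u\one_S\|\le|u|,\qquad\|f_re_i\|\le\eta_n,\qquad\|z\|\le\frac1{\log m},\qquad\|b_\ell\|\le\mu_n^2.
\end{equation}
For $u\in D$ we have in addition the following form of bounded completeness.

\begin{fact}\label{fact:complete}
For every $u\in D$ and $\varepsilon>0$ there is $\kappa>0$ such that $\|u\one_S\|\le\varepsilon$ for all transversals $S$ with $\mu(S)\le\kappa$.
\end{fact}
Indeed, take $\kappa$ so small that $\kappa M(|u|/\varepsilon)\le1$, and $\eta_n|u|\le\varepsilon$ whenever $\mu_n\le\kappa$. Then $y=u\one_S$ satisfies $\|y\|_M\le\varepsilon$ and $\|y\|_0\le\varepsilon$.

We will use the following description of the unit ball.

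\begin{lemma}\label{lem:dec}
Every $z\in X_0$ with $\|z\|<1$ is a sum $z^1+z^2+z^3+z^4$ of vectors of $X_0$ such that for all $m$:
\begin{itemize}
\item[$\mathrm{(i)}$] $\|z^1\|_M\le1$ and $\|z^1\|_0\le1$;
\item[$\mathrm{(ii)}$] the $s$-part of $z^2$ is zero and $\sum_{n\in J_m}\eta_n\|z^2\|_{n,1}\le1$;
\item[$\mathrm{(iii)}$] the $v$-part of $z^3$ is zero and $\sum_{n\in J_m}\|z^3\|_{n,\infty}\le3\log m$;
\item[$\mathrm{(iv)}$] $z^4=\sum c_\ell b_\ell$, and the sum of $|c_\ell|$ over the lines with level in $J_m$ is at most $4^m$.
\end{itemize}
Moreover, if $n\in J_m$, $i\in I_n$ and $\ell$ has level $n$, then
\begin{equation}\label{eq:labels}
|s^z(i)|\le7\log m,\qquad\osc_\ell(z)\le3n^{-3}.
\end{equation}
\end{lemma}
\begin{proof}
Write $z=y+Td$ with the expression in \eqref{eq:norm} less than $1$. Split each $d_m$ into four parts according to (K1)--(K4), sum each part over $m$, and add $y$ to the first sum. This gives (i)--(iv). In (iii) the term $d_m$ contributes at most $2\log m$ and the term $d_{m-1}$ at most $\log m$.

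Only $z^1$ and $z^3$ matter for \eqref{eq:labels}. From $M(|z^1(i)|)\le2^m$ and \eqref{eq:growth} we get $|z^1(i)|\le\max(4,2\log m)\le4\log m$, and the first estimate follows. Since $\|z^1\|_{n,1}\le\eta_n^{-1}\le n$, we have $\osc_\ell(z^1)\le(2n+1)/t_n\le n^{-3}$. The supports of at most two terms $d_m$ meet $\ell$, so $\osc_\ell(z^3)\le2n^{-3}$.
\end{proof}

\section{Construction of a Smooth Bump}\label{sec:bump}
In this section we prove the first half of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:bump}
There is a $C^\infty$-smooth bump on $X$.
\end{proposition}

The main step is the smoothness of the function $\sigma$, defined on $X_0$ by \eqref{eq:sigma}.

\begin{lemma}\label{lem:smooth}
The function $\sigma$ extends to a $C^\infty$-smooth function on $X$.
\end{lemma}
\begin{proof}
Let $\delta=1/50$. Fix $k\ge0$ and $r$, and let $F(\tau,\tau')=a^{(k)}(\tau)(\tau')^k$. Constants $C$ in this proof depend only on $k$. By \eqref{eq:growth},
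\begin{equation}\label{eq:F}
|F|+|\nabla F|\le C\Psi(3t)\quad\text{on }[-t,t]^2.
\end{equation}

\noindent\textsc{Claim.} If $z,h,g\in X_0$ have norm less than $1$ and $F_i:=F(\delta s_r^z(i),\delta s_r^h(i))$, then
$$
\Big|\sum_{i\in I}\mu(i)F_i\,v^g_r(i)\Big|\le C.
$$

Decompose $z$, $h$ and $g$ by Lemma~\ref{lem:dec}. The part $g^3$ contributes nothing. Since $21\delta\le1/2$, the right side of \eqref{eq:F} is at most $Ce^{\sqrt m}$ for $t=7\delta\log m$. So, by \eqref{eq:labels},
$$
|F_i|\le Ce^{\sqrt m}\quad\text{for }i\in I_n,\ n\in J_m.
$$
Hence $g^2$ contributes at most $C\sum_me^{\sqrt m}2^{-m^{2/3}}$, which is finite.

A vector $b_\ell$ contributes only if $\ell$ has colour $r$. If its level is in $J_m$, then by \eqref{eq:F} and \eqref{eq:labels} its contribution has absolute value
$$
\Big|\ave_{i\in\ell^-}F_i-\ave_{i\in\ell^+}F_i\Big|\le Ce^{\sqrt{m+1}}\big(\osc_\ell(z)+\osc_\ell(h)\big)\le Ce^{\sqrt m}8^{-m}.
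$$
Thus $g^4$ contributes at most $C\sum_me^{\sqrt m}2^{-m}$.

It remains to consider $g^1$. Call $n$ exceptional if $\|z^3\|_{n,\infty}+\|h^3\|_{n,\infty}>1$. There are at most $6\log m$ exceptional $n$ in $J_m$, so the corresponding sets $I_n$ contribute at most $C\sum_m(\log m)e^{\sqrt m}2^{-m^{2/3}}$. For $i$ in any other $I_n$ let $\tau_i=\max(|z^1(i)|,|h^1(i)|,|g^1(i)|)$. If $F_i\ne0$, then $\delta(\tau_i+1)>1$, so $\tau_i>49$. By \eqref{eq:F} and \eqref{eq:growth},
$$
|F_i|\,|g^1(i)|\le C\tau_i\Psi(3\delta(\tau_i+1))\le C\tau_i\Psi(\tau_i/2)\le CM(\tau_i).
$$
As $\sum\mu(i)M(\tau_i)\le3$, the \textsc{Claim} is proved.

\medskip

For $k\ge1$ the $k$-th derivative of $t\mapsto\sigma(\delta z+t\delta h)$ at $0$ equals
$$
\delta\sum_{r}\sum_{i}\mu(i)\Big(a^{(k)}(\delta s^z_r)(\delta s^h_r)^kv^z_r+k\,a^{(k-1)}(\delta s^z_r)(\delta s^h_r)^{k-1}v^h_r\Big)(i).
$$
By the \textsc{Claim} and polarisation, for each $k$ the forms $\sigma^{(k)}(z)$, computed in finite-dimensional subspaces of $X_0$, are bounded uniformly in $z\in X_0\cap B(0,\delta)$. Hence $\sigma$ and all $\sigma^{(k)}$ are Lipschitz on this set and extend by continuity to $B(0,\delta)$. The estimates
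$$
\|\sigma^{(k)}(z+h)-\sigma^{(k)}(z)-\sigma^{(k+1)}(z)h\|\le C\|h\|^2
$$
pass to the limit, so the extension of $\sigma$ is $C^\infty$-smooth on $B(0,\delta)$.

Finally, if $z_0\in X_0$, then $\sigma(z_0+h)-\sigma(h)$ is a $C^\infty$-smooth function of finitely many coordinates of $h$. So $\sigma$ has a $C^\infty$-smooth extension to $B(z_0,\delta)$. These balls cover $X$, and the extensions agree by density.
\end{proof}

Let $Z$ be the completion of $X_0$ under the norm obtained by omitting $\|y\|_M$ in \eqref{eq:norm}, and let $V:X\to Z$ extend the identity of $X_0$. Let $\overline Y$ be the closure of $Y$ in $X$.

\begin{lemma}\label{lem:coercive}
There is $c>0$ such that
\begin{align}
\|y\|_M&\le c\|y\|&&\text{for }y\in Y,\label{eq:lower}\\
\|y\|&\le3(1+\sigma(y))+(c+1)\|Vy\|&&\text{for }y\in\overline Y.\label{eq:coercive}
\end{align}
\end{lemma}
\begin{proof}
Since $a'$ is even and non-decreasing on $[0,\infty)$, we have $a(t+q)-a(t-q)\ge2a(q)$ for $q\ge0$ and all $t$. So at a point where $y(i)=u(p,q)$ the inner sum in \eqref{eq:sigma} is
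$$
\big(a(2p+q)-a(2p-q)\big)q+\big(a(2q+p)-a(2q-p)\big)p\ge2M(q)+2M(p).
$$
Hence $\sigma(y)\ge\sum\mu(i)M(|y(i)|/3)$ for $y\in Y$, and by convexity
$$
\|y\|_M\le3(1+\sigma(y)).
$$
As $\sigma$ is bounded near $0$, this gives \eqref{eq:lower}.

If $y=y'+Td$ with $y,y'\in Y$, then $Td\in Y$ and $\|Td\|_M\le c\|d\|_P$. Therefore
$$
\|y\|\le\|y'\|_M+\|y'\|_0+\|d\|_P\le\|y\|_M+(c+1)(\|y'\|_0+\|d\|_P).
$$
Taking the infimum we get \eqref{eq:coercive} on $Y$, and by continuity on $\overline Y$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:bump}}}]
Let $Q:X\to X/\overline Y$ be the quotient map. By \eqref{eq:norm}, the image under $QT$ of the unit ball of $P$ is dense in the unit ball of $X/\overline Y$, so $QT$ is onto. Similarly, $Z$ is a quotient of the direct sum of $P$ and the completion of $(Y,\|\cdot\|_0)$. That completion is also a $c_0$-sum of finite-dimensional spaces. Thus $X/\overline Y$ and $Z$ embed in $c_0$.

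Call a function on $X$ \emph{tame} if it is a continuous function of $Qx$, $Vx$ and finitely many coordinates of $x$. By the results recalled in Section~\ref{sec:prelim}, each tame function is a uniform limit of $C^\infty$-smooth functions.

Composing $Q$ with a continuous right inverse of $QT$ we get a map $d=(d_m):X\to P$ which depends continuously on $Qx$, vanishes at $0$, and satisfies
$$
y(x):=x-Td(x)\in\overline Y.
$$
For $m\ge3$ set
$$
w_m(x):=\int_0^1\max_{h\in K_m}|\sigma'(x-tTd(x))h|\,dt.
$$
The restriction of $\sigma'(z)$ to $P_m$ is a continuous function of finitely many coordinates of $z$. This is clear for $z\in X_0$, and follows for all $z$ by continuity. So $w_m$ is tame. Finite sums $\sum h_m$ with $h_m\in K_m$ have norm at most $1$, hence
$$
\sum_mw_m(x)\le\int_0^1\|\sigma'(x-tTd(x))\|\,dt,
$$
and the right side is continuous in $x$. Integrating $\sigma'$ along the segment from $y(x)$ to $x$ we also get
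\begin{equation}\label{eq:error}
|\sigma(x)-\sigma(y(x))|\le\sum_m\|d_m(x)\|_{P_m}w_m(x).
\end{equation}

Consider the tame functions
$$
g_2(x):=\|Vy(x)\|,\qquad g_m(x):=\|d_m(x)\|_{P_m}\big(1+w_3(x)+\dots+w_m(x)\big)^2\quad(m\ge3).
$$
They vanish at $0$. Since $\sum w_m$ is locally bounded and $d$ is a continuous map into a $c_0$-sum, each point has a neighbourhood on which $g_m\le1/8$ for all large $m$. Choose $C^\infty$-smooth $\tilde g_m$ with $|\tilde g_m-g_m|\le1/8$. Let $\psi(t)=1-\chi(4t)$ and
$$
b(x):=\psi(\sigma(x))\prod_{m\ge2}\psi(\tilde g_m(x)).
$$
Locally all but finitely many factors equal $1$, so $b$ is $C^\infty$-smooth. Also $b(0)=1$.

Let $b(x)\ne0$. Then $\sigma(x)\le1$ and $g_m(x)\le1$ for all $m\ge2$. In particular $\|Vy(x)\|\le1$ and $\|d(x)\|_P\le1$. By \eqref{eq:error},
$$
\sigma(y(x))\le1+\sum_m\frac{w_m(x)}{(1+w_3(x)+\dots+w_m(x))^2}\le1+\int_0^\infty\frac{dt}{(1+t)^2}=2.
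$$
Now \eqref{eq:coercive} gives $\|x\|\le\|y(x)\|+1\le c+11$.
\end{proof}

\section{Necessary Condition for a Bounded Derivative}\label{sec:nc}
Throughout this section $\varphi:X\to\R$ is an $L$-Lipschitz function with locally H\"older derivative, and regular means regular for $\varphi$. Our aim is the following.

\begin{proposition}\label{prop:nc}
For every $x\in X$ and $\varepsilon>0$ the set $\{z:\ \varphi(z)>\varphi(x)-\varepsilon\}$ is unbounded.
\end{proposition}

We first find the coefficients which play for $\varphi$ the role that $a$ plays for $\sigma$. For $\xi\in\R^4$ let
$$
\pi_{n,r}(z,\xi):=\frac1{\mu_n}\ave_{i\in I_n}\varphi'(z+\xi e_i)(f_re_i).
$$
By Fact~\ref{fact:adm} and \eqref{eq:small},
\begin{equation}\label{eq:single}
\max_{i\in I_n}\|\xi e_i\|\to0\quad\text{as }n\to\infty.
\end{equation}

\begin{lemma}\label{lem:limit}
There are functions $\pi_r:X\times\R\to\R$, $1\le r\le4$, such that for every $\xi\in\R^4$
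$$
\pi_{n,r}(z,\xi)\to\pi_r(z,\xi_r)\quad\text{as }n\to\infty,
$$
uniformly for $z$ in any regular ball.
\end{lemma}
\begin{proof}
Fix $r$, a regular ball $B$ and $\xi,\xi'\in\R^4$ with $\xi_r=\xi'_r$. It suffices to show that, uniformly on $B$,
\begin{equation}\label{eq:link}
\pi_{n,r}(z,\xi)-\pi_{n+1,r}(z,\xi')=O(n^{-2}).
\end{equation}
Indeed, the case $\xi=\xi'$ gives the convergence, and the general case shows that the limit depends on $\xi$ only through $\xi_r$.

For $\ell\in\mathcal L_{n,r}$ let $z_\ell=\xi\one_{\ell^-}+\xi'\one_{\ell^+}$. Fix $i\in I_n$, let $\ell_1,\dots,\ell_{N_n}$ be the lines of $\mathcal L_{n,r}$ through $i$, and set $\lambda_j=z_{\ell_j}-\xi e_i$. These vectors have disjoint supports. Consider $\sum c_j\lambda_j$ with $|c_j|\le1$. Its coordinate $s_r$ equals $c_j\xi_r$ on $\ell_j\setminus\{i\}$. Any line other than $\ell_1,\dots,\ell_{N_n}$ meets its support in at most $N_n$ points. By Fact~\ref{fact:adm} and \eqref{eq:small},
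$$
\Big\|\sum c_j\lambda_j\Big\|\le\frac{|\xi|+|\xi'|}{\log m}\qquad(n\in J_m).
$$
So for large $n$ we can apply Lemma~\ref{lem:cube}, on a regular ball slightly larger than $B$, at the point $z+\xi e_i$. We get
$$
\Big\|\ave_{\ell\in\mathcal L_{n,r},\ \ell\ni i}\varphi'(z+z_\ell)-\varphi'(z+\xi e_i)\Big\|=O(n^{-3}),
$$
uniformly in $z\in B$ and $i\in I_n$. The same holds for $i\in I_{n+1}$ with $\xi'e_i$ in place of $\xi e_i$.

By Lemma~\ref{lem:lines}, averaging over $\ell\in\mathcal L_{n,r}$ and $i\in\ell^-$ is the same as averaging over $i\in I_n$ and the lines of $\mathcal L_{n,r}$ through $i$, and likewise for $\ell^+$ and $I_{n+1}$. Since $\mu_n^{-1}\le n$ and $\|f_re_i\|\le1$, it follows that
$$
\ave_{\ell\in\mathcal L_{n,r}}\varphi'(z+z_\ell)b_\ell=\pi_{n,r}(z,\xi)-\pi_{n+1,r}(z,\xi')+O(n^{-2}).
$$
By \eqref{eq:small} the left side is at most $L\mu_n^2$ in absolute value. This proves \eqref{eq:link}.
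\end{proof}

For $u=(\xi,\nu)\in\R^8$ set
$$
\gamma_u(z):=\sum_{r=1}^4\nu_r\pi_r(z,\xi_r).
$$

\begin{lemma}\label{lem:step}
Let $u=(\xi,\nu)\in\R^8$. As $n\to\infty$, uniformly for $z$ in any regular ball,
\begin{align}
\ave_{i\in I_n}\varphi(z+ue_i)-\varphi(z)&=\mu_n\big(\gamma_u(z)+o(1)\big),\label{eq:step1}\\
\ave_{i\in I_n}\varphi'(z+ue_i)(f_re_i)&=\mu_n\big(\pi_r(z,\xi_r)+o(1)\big).\label{eq:step2}
\end{align}
\end{lemma}
\begin{proof}
We have $ue_i=\xi e_i+\sum_r\nu_rf_re_i$ and $\|f_re_i\|\le\eta_n$. So \eqref{eq:single} and the H\"older condition give
\begin{align*}
\varphi(z+ue_i)&=\varphi(z+\xi e_i)+\sum_r\nu_r\varphi'(z+\xi e_i)(f_re_i)+O(\eta_n^{1+\alpha}),\\
\varphi'(z+ue_i)(f_re_i)&=\varphi'(z+\xi e_i)(f_re_i)+O(\eta_n^{1+\alpha}).
\end{align*}
In view of \eqref{eq:eta} and Lemma~\ref{lem:limit}, it remains to check that
$$
\ave_{i\in I_n}\varphi(z+\xi e_i)-\varphi(z)=O(n^{-3}).
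$$
By Fact~\ref{fact:adm} and \eqref{eq:small}, for large $n$ Lemma~\ref{lem:cube} applies to the vectors $\xi e_i$ with $i$ in any $N_n$-element subset of $I_n$. Averaging over all such subsets gives the estimate.
\end{proof}

For a finite set $A$ of integers $n\ge8$ let $S_A$ be the random transversal obtained by choosing one point from each $I_n$, $n\in A$, uniformly and independently. We write $\mu(A)=\sum_{n\in A}\mu_n$.

\begin{lemma}\label{lem:many}
Let $u=(\xi,\nu)\in\R^8$ and let $B(x,3\delta)$ be a regular ball on which $\gamma_u=0$. Let $A_j$ be finite sets with $\min A_j\to\infty$ and $\sup_j\mu(A_j)<\infty$. Assume that $\|u\one_S\|\le\delta$ for every $j$ and every transversal $S\subset\bigcup_{n\in A_j}I_n$. Set $U_j=u\one_{S_{A_j}}$. Then, for each $r$, as $j\to\infty$:
\begin{itemize}
\item[$\mathrm{(i)}$] $\E\varphi(x+U_j)\to\varphi(x)$, and $\E\varphi'(x+U_j)\to\varphi'(x)$ in norm;
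\item[$\mathrm{(ii)}$] $\E\pi_r(x+U_j,\xi_r)\to\pi_r(x,\xi_r)$;
\item[$\mathrm{(iii)}$] $\E\varphi'(x+U_j)(f_r\one_{S_{A_j}})-\mu(A_j)\pi_r(x,\xi_r)\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $G_j(z)=\E\varphi(z+U_j)-\varphi(z)$ for $z\in B(x,2\delta)$. Add the points of $S_{A_j}$ one at a time. All intermediate sums lie in $B(x,3\delta)$, so \eqref{eq:step1} shows that $G_j\to0$ uniformly on $B(x,2\delta)$. The derivatives $G_j'$ satisfy a common H\"older condition there. By \eqref{eq:interp}, $G_j'\to0$ uniformly on $B(x,\delta)$. In particular (i) holds.

If $n$ is fixed and large, then by \eqref{eq:single}
$$
\E\pi_{n,r}(x+U_j,\xi)-\pi_{n,r}(x,\xi)=\frac1{\mu_n}\ave_{i\in I_n}G_j'(x+\xi e_i)(f_re_i)\to0\quad\text{as }j\to\infty.
$$
Since the convergence in Lemma~\ref{lem:limit} is uniform on $B(x,3\delta)$, this gives (ii).

For $n\in A_j$ we condition on the points chosen outside $I_n$ and use \eqref{eq:step2}. Summing over $n$ we get
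$$
\E\varphi'(x+U_j)(f_r\one_{S_{A_j}})=\sum_{n\in A_j}\mu_n\,\E\pi_r\big(x+u\one_{S_{A_j\setminus\{n\}}},\xi_r\big)+o(1).
$$
Part (ii) applies to the sets $A_j\setminus\{n_j\}$ for any choice of $n_j\in A_j$. So the expectations on the right tend to $\pi_r(x,\xi_r)$ uniformly in $n\in A_j$, and (iii) follows.
\end{proof}

Define
$$
\rho(x):=\sup\{\tau\ge0:\ \pi_r(x,t)=0\text{ for all }r\text{ and all }|t|<\tau\}\in[0,\infty].
$$

\begin{lemma}\label{lem:rho}
The function $\rho$ is locally bounded away from zero.
\end{lemma}
\begin{proof}
Let $B(x_0,4\delta)$ be regular, let $x\in B(x_0,\delta)$ and $|t|\le\delta$. Take $u=((t,t,t,t),0)$, so that $\gamma_u=0$ everywhere. For $\Lambda\in\mathbb N$ let $A_j=J_j\cup\dots\cup J_{j+\Lambda-1}$. Then $\mu(A_j)=\Lambda$, and by \eqref{eq:small} Lemma~\ref{lem:many} applies. Since $\|f_r\one_{S_{A_j}}\|\le1$, its part (iii) gives $\Lambda|\pi_r(x,t)|\le L$. As $\Lambda$ is arbitrary, $\rho(x)\ge\delta$.
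\end{proof}

Up to this point local bounds on $\varphi'$ would have been enough. The global bound is used in the next lemma, where the ball need not be regular.

\begin{lemma}\label{lem:global}
Let $u=(\xi,\nu)\in D$, let $R>|u|$, and assume that $\gamma_u=0$ on $B(x,R)$. Then:
\begin{itemize}
\item[$\mathrm{(i)}$] $\pi_r(x,\xi_r)=0$ for $1\le r\le4$;
\item[$\mathrm{(ii)}$] for each $\varepsilon>0$ there is a transversal $S$ such that $\mu(S)=1$ and $\varphi(x+u\one_S)>\varphi(x)-\varepsilon$.
\end{itemize}
\end{lemma}
\begin{proof}
For a transversal $S$ let $x_S=x+u\one_S$, so that $\|x_S-x\|\le|u|$. Fix $\Lambda\in\mathbb N$ and let $H$ be one of the functions
\begin{align}
H(S)&=\pm\big(\varphi'(x_S)(f_r\one_S)+(\Lambda-\mu(S))\pi_r(x_S,\xi_r)\big),\label{eq:H1}\\
H(S)&=\varphi(x_S).\label{eq:H2}
\end{align}
For $z\in B(x,R)$ let $\kappa(z)$ be the largest $\kappa\in\{1,\frac12,\frac14,\dots\}$ for which there is $\delta>0$ such that $B(z,3\delta)$ is a regular ball contained in $B(x,R)$, and $\|u\one_S\|\le\delta$ for all transversals with $\mu(S)\le\kappa$. By Fact~\ref{fact:complete}, $\kappa(z)$ is well defined and locally bounded away from zero.

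\medskip

\noindent\textsc{Claim.} If $\mu(S)<\Lambda$ and $\varepsilon>0$, then there is a transversal $S'\supset S$ such that
$$
\mu(S')=\min\big(\mu(S)+\kappa(x_S),\Lambda\big)\quad\text{and}\quad H(S')>H(S)-\varepsilon.
$$

Indeed, $\theta=\min(\kappa(x_S),\Lambda-\mu(S))$ is a dyadic rational in $(0,1]$. So for all large $j$ there is $A_j\subset J_j$ with $\mu(A_j)=\theta$, and $S\cup S_{A_j}$ is a transversal. We apply Lemma~\ref{lem:many} at $x_S$. In the case \eqref{eq:H1} it shows that $\E H(S\cup S_{A_j})$ tends to
$$
\pm\big(\varphi'(x_S)(f_r\one_S)+\theta\pi_r(x_S,\xi_r)+(\Lambda-\mu(S)-\theta)\pi_r(x_S,\xi_r)\big)=H(S).
$$
In the case \eqref{eq:H2} the limit is $H(S)$ too. For large $j$ we can therefore take as $S'$ one of the values of $S\cup S_{A_j}$.

\medskip

Start with $S_0=\emptyset$. As long as $\mu(S_l)<\Lambda$, obtain $S_{l+1}$ from $S_l$ by the \textsc{Claim} with $2^{-l-1}\varepsilon$ in place of $\varepsilon$. Suppose that this never stops. Then $\mu(S_l)$ converges, and $\kappa(x_{S_l})=\mu(S_{l+1})-\mu(S_l)\to0$. By Fact~\ref{fact:complete} the sequence $(x_{S_l})$ is Cauchy. Its limit lies in $B(x,R)$, and $\kappa$ is bounded away from zero near it, a contradiction.

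Hence there is a transversal $S$ with $\mu(S)=\Lambda$ and $H(S)>H(\emptyset)-\varepsilon$. For \eqref{eq:H2} and $\Lambda=1$ this is (ii). For \eqref{eq:H1} it gives
$$
\pm\Lambda\pi_r(x,\xi_r)<\pm\varphi'(x_S)(f_r\one_S)+\varepsilon\le L+\varepsilon.
$$
Since $\Lambda$ and the sign are arbitrary, (i) follows.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:nc}}}]
We first show that for $0<\tau<\infty$
\begin{equation}\label{eq:double}
\rho\ge\tau\text{ on }B(x,2\tau)\quad\Longrightarrow\quad\rho(x)\ge2\tau.
\end{equation}
Let $|t|<\tau$. The vectors
$$
u(t,0)=\big((2t,2t,t,-t),(0,0,t,-t)\big),\quad u(0,t)=\big((t,-t,2t,2t),(t,-t,0,0)\big)
$$
belong to $D$ and have norm less than $2\tau$. In both of them $\nu_r\ne0$ only if $|\xi_r|=|t|$, so for both $\gamma_u=0$ on $B(x,2\tau)$. Lemma~\ref{lem:global}(i) gives $\pi_1(x,2t)=\pi_2(x,2t)=0$ from the first vector and $\pi_3(x,2t)=\pi_4(x,2t)=0$ from the second. This proves \eqref{eq:double}.

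Suppose that $\rho(x_0)<\infty$ for some $x_0$. Applying \eqref{eq:double} with $\tau=\frac23\rho(x_l)$ we find, by induction on $l$, points $x_{l+1}$ such that
$$
\|x_{l+1}-x_l\|<\tfrac43\rho(x_l),\qquad\rho(x_{l+1})<\tfrac23\rho(x_l).
$$
The sequence $(x_l)$ converges and $\rho(x_l)\to0$, which contradicts Lemma~\ref{lem:rho}.

Thus all $\pi_r$ vanish identically, and so does $\gamma_u$ for every $u\in D$. By Lemma~\ref{lem:global}(ii), for each $u\in D$ there is a transversal $S$ with $\mu(S)=1$ and $\varphi(x+u\one_S)>\varphi(x)-\varepsilon$. From $M(4)>1$ and \eqref{eq:lower} we get
$$
c\|u\one_S\|\ge\|u\one_S\|_M\ge|u|/4,
$$
and $|u|$ can be taken arbitrarily large.
\end{proof}

It remains to collect the results.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
Part (a) is Proposition~\ref{prop:bump}. Let $\varphi$ be a non-zero Lipschitz function on $X$ with locally H\"older derivative. Changing its sign if necessary, we find $x$ with $\varphi(x)>0$. By Proposition~\ref{prop:nc} with $\varepsilon=\varphi(x)$, the support of $\varphi$ is unbounded. This proves (b), since the derivative of a $C^2$-smooth function is locally Lipschitz.
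\end{proof}

\begin{proof}[\textbf{\emph{Proof of Corollary~\ref{cor:main}}}]
The first statement follows from Theorem~\ref{thm:main}(a) and \cite{BF}. Let $\|\cdot\|'$ be an equivalent $C^1$-smooth norm on $X$ and let $f(x)=(1+(\|x\|')^2)^{1/2}$. This function is Lipschitz and $C^1$-smooth. Let $g$ be $C^2$-smooth with $\sup|f-g|<\infty$. Then $g(x)\to\infty$ as $\|x\|\to\infty$, so $1-\chi(g-g(0))$ is a $C^2$-smooth bump. If $g'$ were bounded, this bump would be Lipschitz, contrary to Theorem~\ref{thm:main}(b). Finally, the composition of $1-\chi$ with an equivalent $C^2$-smooth norm would also be a Lipschitz $C^2$-smooth bump.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFGJL}
D. Azagra, R. Fry, J. G\'omez Gil, J. A. Jaramillo and M. Lovo, \emph{$C^1$-fine approximation of functions on Banach spaces with unconditional basis}, Quarterly J. Math. \textbf{56} (2005), 13--20.

\bibitem{BF}
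R. Bonic and J. Frampton, \emph{Smooth functions on Banach manifolds}, J. Math. Mech. \textbf{15} (1966), 877--898.

\bibitem{Davie}
A. M. Davie, \emph{The approximation problem for Banach spaces}, Bull. London Math. Soc. \textbf{5} (1973), 261--266.

\bibitem{DGZ}
R. Deville, G. Godefroy and V. Zizler, \emph{Smoothness and renormings in Banach spaces}, Pitman Monographs \textbf{64}, Longman, Harlow, 1993.

\bibitem{Enflo}
P. Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

\bibitem{FWZ}
M. Fabian, J. H. M. Whitfield and V. Zizler, \emph{Norms with locally Lipschitzian derivatives}, Israel J. Math. \textbf{44} (1983), 262--276.

\bibitem{Fry}
R. Fry, \emph{Approximation by functions with bounded derivative on Banach spaces}, Bull. Austral. Math. Soc. \textbf{69} (2004), 125--131.

\bibitem{Hajek}
P. H\'ajek, \emph{Smooth functions on $c_0$}, Israel J. Math. \textbf{104} (1998), 17--27.

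\bibitem{HJ1}
P. H\'ajek and M. Johanis, \emph{Smooth approximations}, J. Funct. Anal. \textbf{259} (2010), 561--582.

\bibitem{HJ}
P. H\'ajek and M. Johanis, \emph{Smooth analysis in Banach spaces}, De Gruyter, Berlin/Boston, 2014.

\bibitem{ITZ}
M. Ivanov, S. Troyanski and N. Zlateva, \emph{Orlicz functions that do not satisfy the $\Delta_2$-condition and high order Gateaux smoothness in $h_M(\Gamma)$}, arXiv preprint, 2023.

\bibitem{JZ}
W. B. Johnson and M. Zippin, \emph{Subspaces and quotient spaces of $(\sum G_n)_{l_p}$ and $(\sum G_n)_{c_0}$}, Israel J. Math. \textbf{17} (1974), 50--55.

\bibitem{Leung}
D. H. Leung, \emph{Some isomorphically polyhedral Orlicz sequence spaces}, Israel J. Math. \textbf{87} (1994), 117--128.

\bibitem{Wells}
J. Wells, \emph{Differentiable functions on $c_0$}, Bull. Amer. Math. Soc. \textbf{75} (1969), 117--118.

\end{thebibliography}
\end{document}
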